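# Projection-Free Algorithms for Saddle Point Problems with Diagonal Constraints: the Max-Cut Relaxation in Õ(m/ε^{1.5}) Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Projection-free methods for saddle point problems rely on cheap linear optimization. Over the elliptope or the max-norm ball, however, a single linear optimization is already a semidefinite program of Max-Cut type. We show that the diagonal constraints defining these sets cost only logarithmic factors. For convex-strongly-concave problems whose gradients have bounded row sums, we reach primal-dual gap $\epsilon$ with $\tilde O(1/\epsilon)$ rank-one updates, and every iterate is feasible. In particular, the Goemans–Williamson relaxation of a graph with $m$ edges is solved to relative error $\epsilon$ in time $\tilde O(m/\epsilon^{1.5})$. The best previous bound known to us is $\tilde O(m/\epsilon^{3.5})$. For linear objectives we remove the row-sum assumption through an exact strongly convex reformulation. This gives relative error $\epsilon$ for every positive semidefinite or bipartite cost matrix with $\tilde O(1/\epsilon^{1.5})$ matrix-vector products, with no width parameter. We prove that this count is optimal up to logarithmic factors.

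## 1 Introduction

We consider saddle point problems of the form
$$\min_{X\in\mathcal E}\max_{y\in\mathcal Y} f(X,y),\qquad \mathcal E=\{X\in\mathbb R^{n\times n}: X\succeq 0,\ X_{ii}=1\text{ for all }i\},\tag{1}$$
where $f$ is smooth, convex in $X$ and strongly concave in $y$. The set $\mathcal E$ is the elliptope. Its off-diagonal blocks form the max-norm ball, a standard alternative to the nuclear norm ball in matrix learning [24]. The linear case,
$$\mathrm{SDP}(C)=\max_{X\in\mathcal E}\langle C,X\rangle,\tag{2}$$
contains the Goemans–Williamson relaxation of Max-Cut [11] and the Grothendieck relaxation of the cut norm [1].

Chen, Luo, Zhang and Yu [7] solve convex-strongly-concave problems with $\tilde O(1/\epsilon^2)$ linear optimization (LO) calls. They count LO calls because, on the nuclear norm ball, a call needs one singular vector while a projection needs all of them. The underlying goal is to handle hard matrix constraints with few iterations of nearly linear cost.

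On $\mathcal E$, counting LO calls does not reach this goal, because each call is an instance of (2). The fastest nearly linear time method we know for (2) is due to Lee and Padmanabhan [19]. It takes time $\tilde O(m/\epsilon^{3.5})$ for additive error $\epsilon\sum_{ij}|C_{ij}|$, where $C$ has $m$ nonzero entries. One can instead dualize the diagonal constraints, but this loses strong concavity and introduces constants that grow polynomially with $n$.

We avoid both costs and prove three results.

1. **Saddle point problems.** Rescaled Frank-Wolfe (RFW) solves (1) in $\tilde O(1/\epsilon)$ iterations, each costing about one approximate eigenvector computation (Theorem 1). For Max-Cut, its total time is $\tilde O(m/\epsilon^{1.5})$.
2. **Arbitrary cost matrices.** Optimistic Square-Root Sampling (OSRS) solves (2) with $\tilde O(1/\epsilon^{1.5})$ products with $C$ (Theorem 2). Its error is relative whenever $C$ is positive semidefinite or bipartite.
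3. **Optimality.** For positive semidefinite $C$, every randomized algorithm needs $\Omega(1/\epsilon^{1.5})$ products (Theorem 3).

**Related Works.** Frank-Wolfe methods for saddle point problems [7, 9, 10] assume an LO oracle. For the max-norm ball, Jaggi [13] implements that oracle with a semidefinite solver. SketchyCGAL [28] penalizes affine constraints and uses $O(1/\epsilon^2)$ eigenvector computations. The rank-one sketch of Carmon et al. [6] uses $\tilde O((w/\epsilon)^{2.5})$ products for programs of width $w$. In the trace-one normalization the constraints of $\mathcal E$ have width $n$, so these general bounds are polynomial in $n$.

For Max-Cut, Klein and Lu [17] obtained time $\tilde O(mn/\epsilon^3)$, and Arora and Kale [2] introduced the nearly linear time approach improved in [19]. Jambulapati and Tian [14] treat a wider class of games with the same exponent $3.5$. Solutions of rank $O(1/\epsilon)$ are known to exist [5, 20]. For positive semidefinite $C$, Zhao [30] needs only $O(\log n/\epsilon)$ iterations, but each uses dense matrix functions.

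Several ingredients come from earlier work.

- RFW uses matrix multiplicative weights with sampled exponentials [2, 6] and the dual certificate of low-rank methods [16, 20]. Its penalty on concentrated coordinates resembles the one used for balanced separators in [22].
- The reformulation behind OSRS is a variant of Nesterov's square-root formulation [21]. We solve it with the optimistic game dynamics of [26]. Its preprocessing computes a Grothendieck factorization [25] by an iteration similar to that for Lewis weights [8].
- The lower bound combines the Gaussian instance of the Grothendieck problem [1, 5] with the Wishart conditioning of [4]. Rectangular Wishart arguments close to our Lemma 8 appear in [27, 29].

**Paper Organization.** Section 2 fixes the model. Sections 3 and 4 present RFW and OSRS, Section 5 gives the lower bound, and Section 6 concludes. The proofs are in the appendices.

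## 2 Preliminaries and Backgrounds

### 2.1 Notation and Assumptions

Let $n\ge2$. For a matrix, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ are the operator, Frobenius and nuclear norms, and $U_i$ is the $i$-th row of $U$. The max-norm is
$$\|Z\|_{\max}=\min\Big\{\max_i\|U_i\|_2\cdot\max_j\|V_j\|_2:\ Z=UV^\top\Big\}.$$
It dominates every entry of $Z$ and equals $1$ on $\mathcal E$. A *density matrix* is a positive semidefinite matrix of trace one. The notation $\tilde O$ hides powers of logarithms of $n$, $1/\epsilon$ and the problem constants. Running times count real arithmetic operations and Gaussian draws.

**Assumption 1.** The set $\mathcal Y$ is convex and compact, $f$ is continuous, and the following hold on $\mathcal E\times\mathcal Y$.

- $f(\cdot,y)$ is convex and differentiable, and $f(X,\cdot)$ is $\mu$-strongly concave in some norm $\|\cdot\|$.
- For every symmetric $Z$,
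$$|\langle\nabla_Xf(X,y)-\nabla_Xf(X',y'),Z\rangle|\le\big(L_x\|X-X'\|_{\max}+L_{xy}\|y-y'\|\big)\|Z\|_{\max}.$$
- There are known $d_i>0$ with $\sum_j|[\nabla_Xf(X,y)]_{ij}|\le d_i$ for every $i$.

We write $D=\mathrm{Diag}(d)$, $G=\sum_id_i$, $L=L_x+2L_{xy}^2/\mu$ and $F(X)=\max_yf(X,y)$. As in [7], accuracy is measured by
$$\mathrm{Gap}(\hat X,\hat y)=F(\hat X)-\min_{X\in\mathcal E}f(X,\hat y).$$

### 2.2 Oracle Models

- **First order oracle (FO).** Given $X\in\mathcal E$ and $\delta>0$, it returns a point $y$ with $f(X,y)\ge F(X)-\delta$, together with $\nabla_Xf(X,y)$.
- **Matrix-vector oracle (MV).** It multiplies a vector by a linear combination of the gradients seen so far. For (2), it multiplies by $C$.

In our examples the maximization over $y$ takes nearly linear time. If $f(X,\cdot)$ is smooth in a Euclidean norm, conditional gradient sliding [18] performs it without projections. We do not try to economize on this side of the problem.

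### 2.3 Example Application: Robust Matrix Completion

Suppose $m$ entries of a rectangular matrix are observed, with at least one in each row and column. Entry $e$ has a convex, $1$-Lipschitz, $1$-smooth loss $\ell_e$. Represent a matrix of max-norm at most one as an off-diagonal block of $X\in\mathcal E$. The analogue of the robust model in [7] is
$$f(X,y)=\sum_ey_e\ell_e(X_e)-\frac{\lambda}{2m}\|my-\mathbf 1\|_2^2,\qquad \mathcal Y=\Big\{y:\ 0\le y_e\le\frac\beta m,\ \sum_ey_e=1\Big\}.$$
Use the norm $\|y\|=\sqrt m\|y\|_2$, and let $d_i$ be $\beta/(2m)$ times the number of observations in row or column $i$. Then Assumption 1 holds with $G=\beta$ and $L=1+2/\lambda$. Neither constant depends on the dimensions or the observation pattern.

### 2.4 Sampling from a Matrix Exponential

For $b>0$ and $0<\eta<1$, an explicit polynomial of degree $O(\sqrt{\max\{b,\log(1/\eta)\}\log(1/\eta)})$ approximates $e^{-x}$ on $[0,b]$ within $\eta$ [23, Theorem 4.1]. Substituting $x=(\Lambda_+-h)/2$ and $\eta=\zeta e^{-\Lambda_+}/(3n)$ gives the following.

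**Lemma 1.** Let $\Lambda_-,\Lambda_+\ge1$, $\zeta\in(0,1)$ and $\ell=\Lambda_++\log(n/\zeta)$. There is a polynomial $p$ of degree $O(\sqrt{\Lambda_-\ell}+\ell)$ such that every symmetric $H$ with spectrum in $[-\Lambda_-,\Lambda_+]$ satisfies
$$\|p(H)-e^{H/2}\|_F\le\zeta,\qquad \|p(H)^2-e^H\|_*\le\zeta .$$

The procedure $\mathrm{Sample}(H)$ returns $p(H)$ times a fresh standard Gaussian vector.

## 3 Rescaled Frank-Wolfe

A Frank-Wolfe step moves toward a feasible point, and finding a good one requires solving (2). RFW instead adds a rank-one matrix $\gamma uu^\top$ to $X$ and rescales the rows and columns to restore the diagonal. If $C$ is the current gradient, the objective changes to first order by $\gamma u^\top Su$, where
$$S=C-\mathrm{Diag}(\mathrm{diag}(CX)),\qquad \langle S,X'\rangle=\langle C,X'-X\rangle\quad\text{for all }X'\in\mathcal E.\tag{3}$$
The remainder has order $\gamma^2\|u\|_\infty^4$. So we need a vector with small entries for which $u^\top Su$ competes with $\langle S,X^*\rangle$, where $X^*$ is optimal.

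An extreme eigenvector of $S$ can be concentrated on a few coordinates. However, the comparison is needed only on average over the iterations. RFW samples from matrix multiplicative weights, erases the large coordinates, and penalizes them in later rounds. The penalty pays for the erasure.

**Algorithm 1 (RFW).** Start from $X_1=\mathbf 1\mathbf 1^\top$ and $H_0=-(\log n)I$. For $t=1,\dots,T$:

1. Obtain $(y_t,C_t)$ from the FO at $X_t$, and form $S_t$ by (3).
2. Set $H_{t-1/2}=H_{t-1}-\alpha_tD^{-1/2}S_tD^{-1/2}$ and $z_t=\sqrt G\,D^{-1/2}\,\mathrm{Sample}(H_{t-1/2})$.
3. Let $J_t$ be the diagonal projector onto $\{i:z_{t,i}^2>K\}$. Set $u_t=(I-J_t)z_t$.
4. Set $H_t=H_{t-1/2}-8K\alpha_tJ_t$.
5. Set $X_{t+1}=R_t(X_t+\gamma_tu_tu_t^\top)R_t$, where $R_t=\mathrm{Diag}\big((1+\gamma_tu_{t,i}^2)^{-1/2}\big)$.

Output $X_{T+1}$ and $\bar y=\frac2{T(T+1)}\sum_tt\,y_t$.

**Theorem 1.** Suppose Assumption 1 holds and $0<\epsilon\le G$. Run Algorithm 1 with
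$$K=16\log\frac{600G}\epsilon,\qquad T=\Big\lceil\frac{32K^2(G+L)+64KG\log n}\epsilon\Big\rceil,$$
$$\gamma_t=\frac2{t+1},\qquad \alpha_t=\frac{8tG\log n}{\epsilon T(T+1)},\qquad \delta=\frac\epsilon{16T},$$
and use Sample with $\Lambda_-=40KG\log n/\epsilon$, $\Lambda_+=1+\log(40T^2G/\epsilon)$ and $\zeta=\epsilon/(40KG)$. Then every $X_t$ lies in $\mathcal E$, and
$$\mathbb E\,\mathrm{Gap}(X_{T+1},\bar y)\le\epsilon .$$

**Corollary 1.** RFW makes $\tilde O((G+L)/\epsilon)$ FO calls and $\tilde O((G+L)\sqrt G/\epsilon^{1.5})$ MV calls. It returns $X_{T+1}=UU^\top$ with $U\in\mathbb R^{n\times(T+1)}$. If $f$ depends on $m$ known entries of $X$, the time outside the FO is $\tilde O((m+n)(G+L)\sqrt G/\epsilon^{1.5})$.

**Corollary 2.** For a graph with $m$ edges of nonnegative weight, one can compute in time $\tilde O(m/\epsilon^{1.5})$ unit vectors that, with high probability, attain a $1-\epsilon$ fraction of the value of the Max-Cut relaxation. Hyperplane rounding [11] then gives a $0.878(1-\epsilon)$-approximate cut in expectation.

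**Remark 1.** Suppose $f$ is only concave in $y$, the norm on $\mathcal Y$ is Euclidean, and $\mathcal Y$ has diameter $D_{\mathcal Y}$. Subtracting $\epsilon\|y-y_0\|^2/(2D_{\mathcal Y}^2)$, with $y_0\in\mathcal Y$, changes the gap by at most $\epsilon/2$. Theorem 1 then applies with $L=L_x+2L_{xy}^2D_{\mathcal Y}^2/\epsilon$.

## 4 Optimistic Square-Root Sampling

For (2), the error of RFW is $\epsilon\sum_{ij}|C_{ij}|$. When $C$ has many cancellations, this can far exceed $\epsilon\,\mathrm{SDP}(C)$. We now replace the sum by
$$\Gamma(C)=\min\{\mathrm{tr}\,D:\ D\text{ diagonal},\ -D\preceq C\preceq D\}.$$
Always $\Gamma(C)\le\min\{\sum_{ij}|C_{ij}|,\ n\|C\|\}$.

By duality, $\mathrm{SDP}(C)$ is the least trace of a diagonal $D\succeq C$. The constraint $D\succeq-C$ follows from $D\succeq C$ if $C$ is positive semidefinite, or if $C$ is *bipartite*, meaning that it has two zero diagonal blocks covering all indices. In both cases $\Gamma(C)=\mathrm{SDP}(C)$. We assume $C\ne0$ throughout.

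### 4.1 A Strongly Convex Reformulation

The first step finds suitable weights from products alone.

**Lemma 2.** With $O(\log^4n)$ MV calls one can find, with probability at least $0.99$, a positive diagonal $D$ such that $-D\preceq C\preceq D$ and $\mathrm{tr}\,D\le84\,\Gamma(C)$.

Given such a $D$, put $G=\mathrm{tr}\,D$, $\pi_i=D_{ii}/G$ and $B=2I+D^{-1/2}CD^{-1/2}$. Then $I\preceq B\preceq3I$. For $X\in\mathcal E$, the density matrix $\rho_X=D^{1/2}XD^{1/2}/G$ has diagonal $\pi$, and $\langle B,\rho_X\rangle=2+\langle C,X\rangle/G$. Let $v^*=2+\mathrm{SDP}(C)/G$. For $x\in(0,1]^n$ define
$$M(x)=B\,\mathrm{Diag}(x)B-B,\qquad g(\rho,x)=\langle M(x),\rho\rangle+\sum_i\frac{\pi_i}{x_i}.$$

For any $V$ with $n$ rows, set $q_i=\|(BV)_i\|_2^2/\pi_i$, $x_i=\min\{1,q_i^{-1/2}\}$ and $U_i=x_i(BV)_i/\sqrt{\pi_i}$. Let $\mathrm{Round}(V)$ be $UU^\top$ with its diagonal raised to one.

**Proposition 1.**

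(a) If $X^*$ solves (2), then $g(\rho_{X^*},x)\ge v^*$ for every $x$.

(b) The matrix $X=\mathrm{Round}(V)$ lies in $\mathcal E$, and $\langle B,\rho_X\rangle\ge\min_xg(VV^\top,x)$.

Hence $v^*=\max_\rho\min_xg(\rho,x)$, where $\rho$ ranges over all density matrices. The diagonal constraints have disappeared, and $g$ is $2$-strongly convex in $x$ for the norm $(\sum_i\pi_ix_i^2)^{1/2}$. Up to a sign, (2) is thus a convex-strongly-concave problem over the spectrahedron.

### 4.2 The Algorithm

The coupling constant of $g$ can be of order $\sqrt n$ or larger, because a density matrix can concentrate on one coordinate. OSRS avoids this factor by charging every sudden concentration to the movement of its own iterates.

**Algorithm 2 (OSRS).** Compute $D$ by Lemma 2. Start from $H_0=-(\log n)I$, $x_0=\mathbf 1$, $Q_0=0\in\mathbb R^n$ and $V_0=0$. For $t=1,\dots,T$:

1. Set $\nu_t=15$ if $\|V_{t-1}\|_F^2\ge4$, and $\nu_t=0$ otherwise.
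2. Set $H_{t-1/2}=H_{t-1}+\alpha(M(x_{t-1})-\nu_tI)$.
3. Let $V_t$ have $k$ independent columns $\mathrm{Sample}(H_{t-1/2})/\sqrt k$.
4. Set $\hat q_{t,i}=\|(BV_t)_i\|_2^2/\pi_i$, $Q_t=Q_{t-1}+\hat q_t$ and $x_{t,i}=\min\{1,\sqrt{(t+1)/Q_{t,i}}\}$.
5. Set $H_t=H_{t-1}+\alpha(M(x_t)-\nu_tI)$.

Output $\mathrm{Round}(V)$, where $V=[V_1,\dots,V_T]/\sqrt{T+1}$.

**Theorem 2.** Let $C$ be symmetric and $\epsilon\in(0,1)$. Run Algorithm 2 with $\alpha=10^{-3}$, $T=\lceil c\log(n/\epsilon)/\epsilon\rceil$ and $k=\lceil c\log(nT)\rceil$, where $c$ is a large absolute constant. Use Sample with $\Lambda_-=T+\log n$, $\Lambda_+=2$ and $\zeta=1/T$. With probability at least $0.9$, the output $X\in\mathcal E$ satisfies
$$\langle C,X\rangle\ge\mathrm{SDP}(C)-\epsilon\,\Gamma(C).$$
The algorithm makes $O(\epsilon^{-1.5}\log^3(n/\epsilon)+\log^4n)$ MV calls and performs $\tilde O(n/\epsilon^{1.5})$ other operations.

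**Corollary 3.** If $C$ is positive semidefinite or bipartite and has $m$ nonzero entries, then (2) can be solved to relative error $\epsilon$ in time $\tilde O((m+n)/\epsilon^{1.5})$. The solution is returned as a diagonal matrix plus a factored matrix of rank $\tilde O(1/\epsilon)$.

## 5 Lower Bound

An algorithm here may choose arbitrary real query vectors, adaptively and at random, and may do unlimited computation.

**Theorem 3.** There are constants $c_0,\epsilon_0>0$ such that for every $\epsilon\le\epsilon_0$ there is $n\le\epsilon^{-12}$ with the following property. Suppose that, for every positive semidefinite $C\in\mathbb R^{n\times n}$, an algorithm outputs with probability at least $2/3$ a matrix $X\in\mathcal E$ with $\langle C,X\rangle\ge(1-\epsilon)\mathrm{SDP}(C)$. Then it makes at least $c_0/\epsilon^{1.5}$ MV calls in the worst case.

Since $n$ is polynomial in $1/\epsilon$, Theorems 2 and 3 match up to powers of $\log(1/\epsilon)$.

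## 6 Conclusion and Future Works

Under Assumption 1, saddle point problems over the elliptope and the max-norm ball can be solved at the Frank-Wolfe rate with neither projection nor linear optimization over these sets. This lowers the accuracy exponent of the Max-Cut relaxation from $3.5$ to $1.5$.

The exponent $1.5$ is optimal for producing a solution from products with a general positive semidefinite matrix. Our lower bound does not apply to graph Laplacians specifically, or to estimating only the optimal value. These cases remain open, as does removing the row-sum assumption for nonlinear objectives.

## A Proofs for RFW

### A.1 Definitions and Lemmas

For symmetric $H,H'$ let $\Delta(H,H')=\mathrm{tr}\,e^{H'}-\mathrm{tr}\,e^H-\langle e^H,H'-H\rangle$.

**Lemma 3.** With $Y=H'-H$,
$$\|e^{H/2}-e^{H'/2}\|_F^2\le\Delta(H,H')\le\langle e^H,e^Y-I-Y\rangle .$$
Also $\mathrm{tr}\,e^H\ge1+\langle H,\rho\rangle$ for every density matrix $\rho$.

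*Proof.* For real $a,b$, the inequality $(e^{a/2}-e^{b/2})^2\le e^b-e^a-e^a(b-a)$ is equivalent to $1+(b-a)/2\le e^{(b-a)/2}$. Apply it to each pair of eigenvalues of $H$ and $H'$, weight by the squared inner product of the eigenvectors, and sum. This gives the first inequality.

The second is the Golden–Thompson inequality $\mathrm{tr}\,e^{H+Y}\le\mathrm{tr}(e^He^Y)$ [3, §IX.3]. Finally, $\mathrm{tr}\,e^H\ge1+\lambda_{\max}(H)$. ∎

**Lemma 4.** If the FO returns $(y,C)$ at $X$, then for all $X'\in\mathcal E$,
$$F(X')\le f(X,y)+\langle C,X'-X\rangle+\tfrac L2\|X'-X\|_{\max}^2+2\delta .$$

*Proof.* Fix $y'$ and write $s=\|y'-y\|$, $r=\|X'-X\|_{\max}$. Strong concavity at $(y+y')/2$ gives $f(X,y')\le f(X,y)+2\delta-\mu s^2/4$. Smoothness gives
$$f(X',y')\le f(X,y')+\langle C,X'-X\rangle+L_{xy}sr+L_xr^2/2 .$$
Now use $L_{xy}sr-\mu s^2/4\le L_{xy}^2r^2/\mu$ and maximize over $y'$. ∎

**Lemma 5.** The iterates of Algorithm 1 satisfy
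$$F(X_{t+1})\le f(X_t,y_t)+\gamma_tu_t^\top S_tu_t+2(G+L)\gamma_t^2K^2+2\delta .$$

*Proof.* Drop the index $t$ and write $X^+=X_{t+1}$. Put $A=\mathrm{Diag}(\gamma u_i^2)$, $a=\|A\|\le\gamma K$ and $E=I-R$. Taylor's theorem gives $\|E\|\le a/2$ and $\|A/2-E\|\le3a^2/8$.

Multiplication by a diagonal matrix scales the max-norm by at most its operator norm. Also $\|X\|_{\max}=1$ and $\|\gamma uu^\top\|_{\max}\le a$. From
$$X^+-X=-EXR-XE+\gamma Ruu^\top R$$
we get $\|X^+-X\|_{\max}\le2a$. Moreover $X^+-X=\gamma uu^\top-\frac12(AX+XA)+Z$, where
$$Z=(A/2-E)X+X(A/2-E)+EXE+\gamma(Ruu^\top R-uu^\top).$$
Hence $\|Z\|_{\max}\le\frac34a^2+\frac14a^2+a^2=2a^2$. Since $\sum_{ij}|C_{ij}|\le G$, it follows that $\langle C,X^+-X\rangle\le\gamma u^\top Su+2Ga^2$. Apply Lemma 4. ∎

**Lemma 6.** If $z\sim N(0,r)$ and $K\ge8$, then
$$\mathbb E\big[\mathbf 1\{z^2>K\}(4z^2+8K-4Kr)\big]\le12Ke^{-K/8}.$$

*Proof.* Assume $r>0$. For a standard Gaussian $\xi$ and $s>0$, integration by parts and the Mills ratio bound give $\mathbb E[\xi^2\mid|\xi|>s]\le s^2+2$. Thus $\mathbb E[z^2\mid z^2>K]\le K+2r$, and the left side is at most $\Pr(z^2>K)(12K-3Kr)$. This is nonpositive when $r\ge4$. When $r<4$, we have $\Pr(z^2>K)\le e^{-K/8}$. ∎

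### A.2 Proof of Theorem 1

Step 5 preserves positive semidefiniteness and the unit diagonal. Dividing $f,d,\epsilon$ by $G$ leaves the iterates unchanged, so assume $G=1$.

We first analyze a modified process in which Sample uses the exact matrix $e^{H/2}$ whenever $\lambda_{\max}(H)>\Lambda_+$. Put $\tilde S_t=D^{-1/2}S_tD^{-1/2}$ and $\rho_t=e^{H_{t-1/2}}$.

Since $|(C_tX_t)_{ii}|\le d_i$, row $i$ of $S_t$ has absolute sum at most $2d_i$. Hence $\|\tilde S_t\|\le2$. The parameters satisfy
$$8K\alpha_t\le1,\qquad \sum_t\alpha_t=\frac{4\log n}\epsilon .$$
So $H_{t-1/2}\succeq-\Lambda_-I$ always, and the covariance $\tilde\rho_t$ of the sample satisfies $\|\tilde\rho_t-\rho_t\|_*\le\zeta$.

**The potential.** Lemma 3 and the bound $1-e^{-s}\ge s/2$ on $[0,1]$ give
$$\mathrm{tr}\,\rho_t\le\mathrm{tr}\,e^{H_{t-1}}-\alpha_t\langle\rho_t,\tilde S_t\rangle,\qquad \mathrm{tr}\,e^{H_t}\le\mathrm{tr}\,\rho_t-4K\alpha_t\langle\rho_t,J_t\rangle .$$
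With $c_t=\langle\rho_t,\tilde S_t+4KJ_t\rangle$, this yields
$$\mathrm{tr}\,e^{H_t}\le1-\sum_{s\le t}\alpha_sc_s.\tag{4}$$
Apply the last claim of Lemma 3 to $H_T$ and $D^{1/2}XD^{1/2}$, for $X\in\mathcal E$. On every sample path,
$$\sum_t\alpha_t\big(c_t-8K\langle D,J_t\rangle\big)\le\log n+\min_{X\in\mathcal E}\sum_t\alpha_t\langle S_t,X\rangle.\tag{5}$$

**The cost of erasing.** Fix $t$, drop it from $z_t$, and let $\mathcal J=\{i:z_i^2>K\}$. If $i$ or $j$ lies in $\mathcal J$, then so does the index of the larger of $|z_i|,|z_j|$. For such pairs,
$$|z_iz_j|\le z_i^2\mathbf 1\{i\in\mathcal J\}+z_j^2\mathbf 1\{j\in\mathcal J\}.$$
The row-sum bound therefore gives $u_t^\top S_tu_t\le z^\top S_tz+4\sum_{i\in\mathcal J}d_iz_i^2$.

Condition on everything before the sample is drawn. Then $z_i\sim N(0,r_i)$ with $r_i=(\tilde\rho_t)_{ii}/d_i$, and $z^\top S_tz$ has mean $\langle\tilde S_t,\tilde\rho_t\rangle$. By Lemma 6,
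$$\begin{aligned}\mathbb E\big[u_t^\top S_tu_t-c_t+8K\langle D,J_t\rangle\big]
&\le(2+4K)\zeta+\sum_id_i\,\mathbb E\big[\mathbf 1\{z_i^2>K\}(4z_i^2+8K-4Kr_i)\big]\\
&\le\epsilon/8+12Ke^{-K/8}\le\epsilon/4.\end{aligned}\tag{6}$$
The last step uses $Ke^{-K/16}\le6$.

Let $\omega_t=t(t+1)/2$, so that $\alpha_t=4t\log n/(\epsilon\omega_T)$. Combining (5) and (6),
$$\mathbb E\sum_tt\,u_t^\top S_tu_t\le\mathbb E\min_{X\in\mathcal E}\sum_tt\langle S_t,X\rangle+\frac{\epsilon\omega_T}2.\tag{7}$$

**The gap.** Multiply Lemma 5 by $\omega_t$. Use $\omega_t\gamma_t=t$, $\omega_t\gamma_t^2\le2$ and $f(X_t,y_t)\le F(X_t)$, and sum:
$$\omega_TF(X_{T+1})\le\sum_tt\big[f(X_t,y_t)+u_t^\top S_tu_t\big]+4(G+L)K^2T+2\delta T\omega_T .$$
By (3) and convexity, $f(X_t,y_t)+\langle S_t,X\rangle\le f(X,y_t)$. Concavity in $y$ and (7) now give
$$\mathbb E\,\mathrm{Gap}(X_{T+1},\bar y)\le\frac\epsilon2+\frac{8(G+L)K^2}{T+1}+2\delta T\le\frac{7\epsilon}8 .$$

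**Removing the modification.** Since $|u_t^\top S_tu_t|\le2K$, (6) gives $-\mathbb Ec_t\le2K+1$. By (4), $\mathbb E\,\mathrm{tr}\,e^{H_t}\le T$. Also $\|H_{t-1/2}-H_{t-1}\|\le1$. By Markov's inequality, some $H_{t-1/2}$ has an eigenvalue above $\Lambda_+$ with probability at most $T^2e^{1-\Lambda_+}=\epsilon/40$. Outside this event the two processes coincide.

Each $f(\cdot,y)$ varies by at most $2$ on $\mathcal E$. Hence $f(X,y_t)\ge F(X_{T+1})-4-\delta$ for all $X$ and $t$, and the gap never exceeds $5$. The exceptional event contributes at most $\epsilon/8$. ∎

### A.3 Proof of Corollaries 1 and 2

Each $H_{t-1/2}$ is a diagonal matrix plus a diagonally scaled combination of gradients. By Lemma 1, a sample takes $\tilde O(\sqrt{G/\epsilon})$ MV calls.

If $f$ depends on $m$ entries, we store only those entries of $X_t$ and of the accumulated gradient. An MV call then costs $O(m+n)$, as does the rest of an iteration. The columns of $U$ are $R_T\cdots R_1\mathbf 1$ and $\sqrt{\gamma_t}R_T\cdots R_tu_t$. One backward pass computes them in time $O(nT)$. This proves Corollary 1.

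For Max-Cut, delete isolated vertices and take $f(X)=-\frac14\langle\mathcal L,X\rangle$, where $\mathcal L$ is the Laplacian and $\mathcal Y$ is a point. Then $L=0$, and $d_i$ is half the weighted degree of $i$. So $G$ is the total edge weight, which is at most twice the optimum.

Accuracy $\epsilon G/4$ gives expected relative error at most $\epsilon/2$. By Markov's inequality, the best of $O(\log n)$ independent runs has relative error at most $\epsilon$ with high probability. ∎

## B Proofs for OSRS

### B.1 Proof of Lemma 2

Write $\Gamma=\Gamma(C)$. Let $p$ be the least power of two with $p\ge\max\{2,\log_2n\}$. Start with $D=\mathrm{Diag}(d)=I$ and repeat the following steps.

1. Put $A=D^{-1/2}CD^{-1/2}$ and $s_i=(A^p)_{ii}$. Estimate all $s_i$ within a factor $1\pm0.1$ by applying $A^{p/2}$ to $O(\log n)$ Gaussian vectors. Call the estimates $\hat s_i$.
2. Let $\sigma,\hat\sigma$ be $s,\hat s$ normalized to sum one, and let $\mathcal I=\{i:\hat\sigma_i\ge5d_i/\mathrm{tr}\,D\}$.
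3. If $\hat\sigma(\mathcal I)\le1/80$, return $(2\sum_i\hat s_i)^{1/p}D$. Otherwise multiply $d_i$ by $2^{1/p}$ for all $i\in\mathcal I$.

We allow $O(\log^2n)$ rounds and return $I$ if the procedure has not stopped. With probability at least $0.99$ all estimates are accurate, which we now assume. Then $\sigma_i\ge4d_i/\mathrm{tr}\,D$ on $\mathcal I$, and $\sigma_i\le7d_i/\mathrm{tr}\,D$ off $\mathcal I$.

**Termination.** Consider $\Xi=(\mathrm{tr}\,D)^p\,\mathrm{tr}\,A^p$. For symmetric $E,A$ and $p$ a power of two, $\mathrm{tr}(EA)^p\le\mathrm{tr}(E^pA^p)$ [3, §IX.3]. Take $E$ diagonal, equal to $2^{-1/p}$ on $\mathcal I$ and $1$ elsewhere. This shows that an update multiplies $\mathrm{tr}\,A^p$ by at most $1-\sigma(\mathcal I)/2$.

The update multiplies $\mathrm{tr}\,D$ by at most $1+\sigma(\mathcal I)/(4p)$. Since $\sigma(\mathcal I)\ge1/100$ at an update, $\log\Xi$ drops by at least $1/400$.

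Initially $\Xi^{1/p}\le2n\|C\|\le2n\Gamma$. At all times $\Xi^{1/p}\ge\|A\|\,\mathrm{tr}\,D\ge\Gamma$. So there are at most $400p\log(2n)$ updates, using $O(\log^4n)$ MV calls.

**Quality.** At termination, $\sigma(\mathcal I)\le1/64$. Let $U=A^{p/2}/\sqrt{\mathrm{tr}\,A^p}$ and $V=U\,\mathrm{sign}(A)$. Row $i$ of each has squared norm $\sigma_i$. By the power mean inequality,
$$\langle A,UV^\top\rangle=\frac{\mathrm{tr}\,|A|^{p+1}}{\mathrm{tr}\,A^p}\ge n^{-1/p}\|A\|\ge\frac{\|A\|}2 .$$
Zeroing the rows of $U$ and $V$ in $\mathcal I$ changes this by at most $2\|A\|\sqrt{\sigma(\mathcal I)}\le\|A\|/4$. What remains equals $\langle C,U'V'^\top\rangle$, where all rows of $U',V'$ have squared norm at most $7/\mathrm{tr}\,D$.

If $D^*$ attains $\Gamma$, polarization gives $u^\top Cv\le\frac12(u^\top D^*u+v^\top D^*v)$. Summing over the columns of $U',V'$ yields $\|A\|/4\le7\Gamma/\mathrm{tr}\,D$. The factor in step 3 lies in $[\|A\|,3\|A\|]$. So the returned matrix dominates $\pm C$ and has trace at most $84\Gamma$. ∎

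### B.2 Proof of Proposition 1

Write $E=\mathrm{Diag}(x)$.

(a) We have $M(x)+E^{-1}-B=(EB-I)^\top E^{-1}(EB-I)\succeq0$. Pair this with $\rho_{X^*}$, whose diagonal is $\pi$.

(b) Since $\|U_i\|_2^2=x_i^2q_i\le1$, we have $X\in\mathcal E$. With $W=EBV$,
$$\rho_X=WW^\top+\mathrm{Diag}\big(\pi_i(1-x_i^2q_i)\big).$$
Use $\langle B,(W-V)(W-V)^\top\rangle\ge0$ and $B_{ii}\ge1$ to get
$$\langle B,\rho_X\rangle\ge\sum_i\pi_i\big(2x_iq_i+1-x_i^2q_i\big)-\langle B,VV^\top\rangle .$$
The bracket is $1+q_i$ if $q_i\le1$ and $2\sqrt{q_i}$ otherwise. In both cases it equals $x_iq_i+1/x_i$, so the right side is $g(VV^\top,x)$. ∎

### B.3 A Scalar Lemma

Fix a coordinate and drop its index. Then $x_t$ minimizes $\Phi_t(x)=xQ_t+(t+1)/x$ over $(0,1]$. Let $\chi_t=\Phi_{t-1}(x_t)-\Phi_{t-1}(x_{t-1})\ge0$, so that
$$\Phi_t(x_t)-\Phi_{t-1}(x_{t-1})=x_t\hat q_t+1/x_t+\chi_t.\tag{8}$$

**Lemma 7.** Either $\hat q_t>15Q_{t-1}$, or
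$$|x_t-x_{t-1}|\,\hat q_t\le6\chi_t+\frac4{t\,x_t}.$$

*Proof.* Write $a=x_{t-1}$, $b=x_t$ and $Q=Q_{t-1}$. We have $Q\le t/a^2$, with equality if $a<1$. Likewise $Q+\hat q_t\le(t+1)/b^2$, with equality if $b<1$. The case $a=b$ is trivial.

If $b>a$, then $Q=t/a^2$. Hence $\hat q_t\le1/b^2$ and $b^2\le a^2(1+1/t)$. This gives $(b-a)\hat q_t\le1/(2tb)$.

If $b<a/4$, then $Q+\hat q_t>16t/a^2\ge16Q$, which is the first alternative.

Finally let $a/4\le b<a$. Put $h=t/(ab)-Q$. Then $\chi_t=(a-b)h$ and $h\ge t(a-b)/(a^2b)$. Therefore
$$\hat q_t=\frac1{b^2}+h+\frac{t(a-b)}{ab^2}\le\frac1{b^2}+5h .$$
By the AM-GM inequality,
$$\frac{a-b}{b^2}\le\frac{t(a-b)^2}{a^2b}+\frac{a^2}{4tb^3}\le\chi_t+\frac4{tb}.$$
These two bounds give the claim. ∎

### B.4 Proof of Theorem 2

Condition on the success of Lemma 2. Put
$$\rho_t=e^{H_{t-1/2}},\qquad P_t=p(H_{t-1/2}),\qquad q_{t,i}=\|(BP_t)_i\|_2^2/\pi_i,\qquad q_0=0 .$$
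Note that $-3I\preceq M(x)\preceq6I$, so $H_{t-1/2}\succeq-\Lambda_-I$ always.

Let $\theta=1/50$. Let $\mathcal G_t$ be the event that, for all $s\le t$, the squared row norms of $V_s$ and $BV_s$ are within a factor $1\pm\theta$ of those of $P_s$ and $BP_s$. For a nonzero row, the ratio is conditionally distributed as $\chi^2_k/k$. Hence $\Pr(\mathcal G_T^c)\le T^{-2}$.

**Bounded traces.** We claim that on $\mathcal G_{t-1}$,
$$\mathrm{tr}\,\rho_t\le6,\qquad \nu_t(\mathrm{tr}\,\rho_t-1)\ge0.\tag{9}$$
In particular, Lemma 1 applies to $P_t$. The claim is clear for $t=1$. For the induction step, note that
$$H_{t+1/2}-H_{t-1/2}=\alpha\big(2M(x_t)-M(x_{t-1})-\nu_{t+1}I\big).$$
If $\nu_{t+1}=15$, then $\mathrm{tr}\,\rho_t\ge3$ and this increment has spectrum in $[-27\alpha,0]$. Hence $1\le\mathrm{tr}\,\rho_{t+1}\le6$. If $\nu_{t+1}=0$, then $\mathrm{tr}\,\rho_t\le5$ and $\mathrm{tr}\,\rho_{t+1}\le5e^{15\alpha}\le6$.

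Until the last step of the proof we work on $\mathcal G_T$. There $\|P_t\|_F^2$ and $\|V_t\|_F^2$ are at most $7$, so
$$\sum_i\frac{\pi_i}{x_{t,i}}\le1+\Big(\sum_i\frac{\pi_iQ_{t,i}}{t+1}\Big)^{1/2}\le9.\tag{10}$$

**The matrix player.** Define
$$a_t=\Delta(H_{t-1/2},H_{t-1}),\qquad b_t=\Delta(H_{t-1/2},H_t),$$
$$e_t=\sum_i\pi_i|x_{t,i}-x_{t-1,i}|\,q_{t,i},\qquad w_t=\sum_i\pi_i\chi_{t,i}.$$
By the definition of $\Delta$,
$$\mathrm{tr}\,e^{H_t}-\mathrm{tr}\,e^{H_{t-1}}=\langle\rho_t,H_t-H_{t-1}\rangle+b_t-a_t .$$
Sum over $t$ and apply Lemma 3 with $\rho_{X^*}$. By (9) the terms containing $\nu_t$ can be dropped. Proposition 1(a) then gives
$$Tv^*-\sum_tg(\rho_t,x_t)\le\frac1\alpha\Big(\log n+\sum_t(b_t-a_t)\Big).\tag{11}$$

The matrix $Y=H_t-H_{t-1/2}=\alpha B\,\mathrm{Diag}(x_t-x_{t-1})B$ has norm at most one, so $e^Y-I-Y\preceq Y^2$. By Lemma 3,
$$b_t\le\|Y\rho_t^{1/2}\|_F^2\le2\|YP_t\|_F^2+2\zeta^2\le18\alpha^2e_t+2\zeta^2.\tag{12}$$

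Let $\xi_t=\langle M(x_{t-1}),P_t^2-V_tV_t^\top\rangle$. Since $|\hat q_{t,i}-q_{t,i}|\le\theta q_{t,i}$,
$$g(\rho_t,x_t)-g(V_tV_t^\top,x_t)\le6\zeta+\xi_t+\theta e_t.\tag{13}$$

**The vector player.** Summing (8) over rounds and coordinates gives
$$(T+1)\min_xg(VV^\top,x)=1+\sum_t\big(g(V_tV_t^\top,x_t)+w_t\big).$$
Let $\mathrm{err}=v^*-\langle B,\rho_X\rangle$. Combine this identity with (11)–(13), Proposition 1(b) and $\zeta=1/T$:
$$(T+1)\,\mathrm{err}\le O(\log n)+\sum_t\xi_t+\sum_t\Big((18\alpha+\theta)e_t-w_t-\frac{a_t}\alpha\Big).\tag{14}$$

**Absorbing $e_t$.** If the first alternative of Lemma 7 holds for coordinate $i$, then $q_{t,i}\ge4q_{t-1,i}$. In that case $q_{t,i}\le4(\sqrt{q_{t,i}}-\sqrt{q_{t-1,i}})^2$. For the other coordinates, use $q_{t,i}\le2\hat q_{t,i}$ and the second alternative. With (10),
$$e_t\le12w_t+\frac{72}t+4\sum_i\pi_i\big(\sqrt{q_{t,i}}-\sqrt{q_{t-1,i}}\big)^2 .$$
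The last sum is $O(1)$ for $t=1$. For $t\ge2$ it is at most $9\|P_t-P_{t-1}\|_F^2$. Passing through $e^{H_{t-1}/2}$ and using Lemma 3,
$$\|P_t-P_{t-1}\|_F\le\sqrt{a_t}+\sqrt{b_{t-1}}+2\zeta .$$
Hence $\sum_te_t\le12\sum_tw_t+108\sum_t(a_t+b_t)+O(\log T)$. Substitute (12) and use $108\cdot18\alpha^2\le\frac12$:
$$\sum_te_t\le24\sum_tw_t+216\sum_ta_t+O(\log T).$$
Since $18\alpha+\theta=0.038<1/24$, the last sum in (14) is at most $O(\log T)$. Thus, on $\mathcal G_T$,
$$(T+1)\,\mathrm{err}\le O(\log(nT))+\sum_t\xi_t .$$

**Conclusion.** The variable $\xi_t\mathbf 1_{\mathcal G_{t-1}}$ has mean zero and, by (9), second moment $O(1)$. By Cauchy–Schwarz,
$$\mathbb E[\xi_t\mathbf 1_{\mathcal G_T}]=-\mathbb E[\xi_t\mathbf 1_{\mathcal G_{t-1}\setminus\mathcal G_T}]\le O(1/T).$$
Always $0\le\mathrm{err}\le2$. Therefore
$$\mathbb E\big[\mathrm{SDP}(C)-\langle C,X\rangle\big]=G\,\mathbb E\,\mathrm{err}\le O\Big(\frac{\Gamma(C)\log(nT)}T\Big)\le\frac{\epsilon\,\Gamma(C)}{20}$$
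for large enough $c$. Markov's inequality and Lemma 2 give success probability at least $0.9$.

Every $H_{t-1/2}$ has the form $aI+bB+B\,\mathrm{Diag}(w)B$, so a product with it takes two MV calls. There are $kT$ samples, each of degree $O(\sqrt{T\log(nT)})$. This gives the stated cost. Corollary 3 follows from $\Gamma(C)=\mathrm{SDP}(C)$. ∎

## C Proof of the Lower Bound

### C.1 A Lemma on Random Kernels

Let $A$ be an $N\times(N-k)$ standard Gaussian matrix and $W=AA^\top/(9N)$. Let $Z\in\mathbb R^{N\times k}$ be an orthonormal basis of $\ker W$, and put $\Pi=ZZ^\top$.

**Lemma 8.** Let $v_1,\dots,v_s$ be orthonormal, with each $v_j$ determined by $Wv_1,\dots,Wv_{j-1}$ and independent randomness. Let $P$ project onto their span. If $s+k\le N/2$, then
$$\mathbb E\,\mathrm{tr}(\Pi P)\le4sk/N .$$

*Proof.* Let $\mathcal V_j=\mathrm{span}(v_1,\dots,v_j)$ and $\mathcal H_j=A^\top\mathcal V_j$. After step $j$, reveal $A^\top$ on $\mathcal V_j$ and $A$ on $\mathcal H_j$. This determines all answers so far.

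The unrevealed block $A_j:\mathcal H_j^\perp\to\mathcal V_j^\perp$ is conditionally a standard Gaussian $(N-j)\times(N-k-j)$ matrix. Indeed, step $j$ reveals one row of $A_{j-1}$, in a direction fixed by the past. It then reveals one column, in a direction fixed by that row. By rotation invariance, the remaining block stays standard Gaussian.

Almost surely $A^\top$ maps $\mathcal V_j$ bijectively onto $\mathcal H_j$. It follows that orthogonal projection onto $\mathcal V_j^\perp$ maps $\ker A^\top$ bijectively onto $\ker A_j^\top$. Let $Z_j$ be this projection applied to $Z$. Its range is conditionally a uniform $k$-dimensional subspace of $\mathcal V_j^\perp$.

Let $\beta_j$ be the squared length of the projection of $v_j$ onto the range of $Z_{j-1}$. Then $\beta_j$ has distribution $\mathrm{Beta}(k/2,(N-j+1-k)/2)$. The matrix determinant lemma gives
$$\det(Z_j^\top Z_j)=(1-\beta_j)\det(Z_{j-1}^\top Z_{j-1}).$$
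Since $Z_s^\top Z_s=I-Z^\top PZ$,
$$\mathrm{tr}(\Pi P)\le-\log\det(Z_s^\top Z_s)\le\sum_{j\le s}\frac{\beta_j}{1-\beta_j}.$$
The $j$-th term has mean $k/(N-j-k-1)\le4k/N$. ∎

### C.2 Proof of Theorem 3

Let $k=\lfloor1/\epsilon\rfloor$ and $N=\lfloor k^{3/2}/300\rfloor$, with $\epsilon$ small. We use the bounds $\Pr(\|A\|>3\sqrt N)\le e^{-N/2}$ and $\mathbb E\|A^+\|\le e\sqrt N/k$ [12, Propositions 10.1–10.3]. With Markov's inequality, they show that with probability at least $0.89$,
$$\text{all nonzero eigenvalues of }W\text{ lie in }[12/k,\,1].\tag{15}$$

**The instance.** Choose points $\xi_1,\dots,\xi_n\in\mathbb R^N$ and probabilities $\pi_i>0$ that match all standard Gaussian moments of degree at most $8$. Carathéodory's theorem, applied to the product Gauss–Hermite rule, gives such points with $n\le\binom{N+8}8\le\epsilon^{-12}$. Write $\mathbb E_\pi$ and $\|\cdot\|_{L^p}$ for means and norms under this distribution. Define
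$$C_{ij}=\pi_i\pi_j\,\xi_i^\top(I-W)\xi_j .$$
One product with $W$ simulates one product with $C$. Under (15), $C\succeq0$.

For $X\in\mathcal E$, write $X_{ij}=\langle u_i,u_j\rangle$ with unit vectors $u_i$. Put $V=\sum_i\pi_i\xi_iu_i^\top$ and $\sigma=VV^\top$. The matrix $\sigma$ is determined by $X$. Since $\mathbb E_\pi\xi\xi^\top=I$,
$$\sum_i\pi_i\|u_i-V^\top\xi_i\|_2^2=1-\mathrm{tr}\,\sigma,\qquad \langle C,X\rangle=\mathrm{tr}\,\sigma-\langle W,\sigma\rangle.\tag{16}$$

**The optimum is close to one.** Assume (15). Take $u_i$ to be a unit vector in the direction of $Z^\top\xi_i$, chosen arbitrarily if that vector is zero. Let $s=\|Z^\top\xi\|_2^2$. Using $I-W\succeq\Pi$, then Cauchy–Schwarz, then Hölder,
$$\mathrm{SDP}(C)\ge\|Z^\top V\|_F^2\ge\frac{(\mathbb E_\pi\sqrt s)^2}k\ge\frac{(\mathbb E_\pi s)^3}{k\,\mathbb E_\pi s^2}=\frac k{k+2}.$$
A successful output therefore has $\langle C,X\rangle\ge1-3/k$. By (16), its matrix $\sigma$ satisfies $0\le1-\mathrm{tr}\,\sigma\le3/k$ and $\langle W,\sigma\rangle\le3/k$. With (15), this gives
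$$\langle\Pi,\sigma\rangle\ge1-\frac3k-\frac14\ge\frac12.\tag{17}$$

**A successful output is spread out.** Let $r=\xi^\top\sigma\xi$. Since the $u_i$ are unit vectors, (16) gives $\|\sqrt r-1\|_{L^2}^2\le3/k$. Moment matching gives $\mathrm{Var}_\pi(r)=2\|\sigma\|_F^2$ and $\mathbb E_\pi r^2\le3$.

Gaussian polynomials of degree at most two satisfy $\|\cdot\|_{L^4}\le3\|\cdot\|_{L^2}$ [15, Theorem 5.10]. Moment matching transfers this to $r-1$ under $\pi$. By Hölder,
$$\|r-1\|_{L^2}^2\le\|\sqrt r-1\|_{L^2}\,\|\sqrt r+1\|_{L^4}\,\|r-1\|_{L^4}\le7\sqrt{3/k}\;\|r-1\|_{L^2}.$$
Consequently
$$\|\sigma\|_F^2\le75/k.\tag{18}$$

**Few queries cannot give both properties.** Suppose the algorithm makes at most $q=\lfloor10^{-5}N\rfloor$ calls. On inputs outside its promise, stop it after $q$ calls, and replace any invalid output by $I$.

After it finishes, query $W$ on the top $q$ eigenvectors of $\sigma$. Orthonormalize all queries and pad their number to $2q$. By Lemma 8 and Markov's inequality, with probability at least $0.9$ the projector $P$ onto their span satisfies $\mathrm{tr}(\Pi P)\le8\cdot10^{-4}k$.

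The remaining eigenvalues of $\sigma$ are at most $1/q$. If (18) also holds, then for small $\epsilon$,
$$\langle\Pi,\sigma\rangle\le\|\sigma\|_F\|P\Pi P\|_F+\frac kq\le\sqrt{\frac{75}k\,\mathrm{tr}(\Pi P)}+\frac kq\le\frac14+\frac kq<\frac12 .$$
So (17) and (18) hold together with probability at most $0.1$. But both hold whenever (15) holds and the algorithm succeeds, which has probability at least $0.89\cdot\frac23$. This contradiction shows that more than $q=\Omega(\epsilon^{-3/2})$ calls are needed. ∎
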